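\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\newcommand{\e}{\epsilon}
\newcommand{\lb}{\lambda}
\newcommand{\db}{\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Multi-phase and Painlev\'e II asymptotics for the defocusing nonlinear Schr\"odinger and Camassa-Holm equations in the small dispersion limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the small dispersion limit of the defocusing nonlinear Schr\"odinger equation and of the Camassa-Holm equation, for smooth initial data of arbitrary shape. At every positive time, and outside a closed set of positions of Hausdorff dimension zero, we prove pointwise theta function asymptotics, including all phases. At the leading edge of the oscillatory zone created by a generic gradient catastrophe, we prove that the amplitude of the oscillations is given by the Hastings-McLeod solution of Painlev\'e II, as Claeys and Grava conjectured for these two equations. The proof uses a $\db$-problem for a transfer matrix and needs no scattering data.
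\end{abstract}

\section{Introduction and statement of results}

When a solution of a hyperbolic equation breaks, a small dispersive perturbation replaces the shock by a zone of rapid oscillations. The rigorous theory of this zone was built for the Korteweg-de Vries (KdV) equation. Lax and Levermore \cite{LL} found the weak limit. Venakides \cite{V} and Deift, Venakides, and Zhou \cite{DVZ} described the oscillations by theta functions, whose parameters obey the Whitham equations \cite{FFM}. For analytic data with a single hump, Claeys and Grava resolved the point of gradient catastrophe \cite{CG1}, the leading edge \cite{CG}, and the trailing edge \cite{CG3}. In the spirit of Dubrovin's universality conjecture \cite{D}, they predicted in \cite{CG} that the Painlev\'e II behavior at the leading edge is shared by other equations, and they named two of them.

\medskip

These are the defocusing nonlinear Schr\"odinger (NLS) equation
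\begin{equation}\label{NLS}
i\e\psi_t+\tfrac12\e^2\psi_{xx}-|\psi|^2\psi=0,\qquad \psi(x,0)=\sqrt{n_0(x)}\,e^{i\vartheta_0(x)/\e},
\end{equation}
and the Camassa-Holm (CH) equation \cite{CH}
\begin{equation}\label{CHeq}
m_t+um_x+2u_xm=0,\qquad m=u-\e^2u_{xx},\qquad u(x,0)=u_0(x).
\end{equation}
The version of CH with a linear dispersion term reduces to (\ref{CHeq}) by adding a constant to $u$ and passing to a moving frame.

Much less is known here than for KdV. For NLS, Grenier \cite{Gre} treated times before breaking, Jin, Levermore, and McLaughlin \cite{JLM} found the weak limit for soliton ensembles attached to single-well data, and Jenkins \cite{Jen} obtained pointwise asymptotics for a step. For CH, the description of the oscillatory zone and its leading edge rests on formal expansions and numerics \cite{AGK}. We know of no pointwise result in the oscillatory zone for general smooth data for either equation.

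\medskip

We prove such a result for all times, and we prove the prediction of \cite{CG} for both equations. Throughout, $q$ denotes the Hastings-McLeod solution \cite{HM} of
\[
q''=sq+2q^3,\qquad q(s)\sim{\rm Ai}(s)\quad\mbox{as }s\to+\infty .
\]
It is smooth on the real line.

\subsection{Statement of results}

\begin{assumptions}\label{ass}
\begin{itemize}
\item[(a)] For NLS, $n_0$ and $\vartheta_0'$ are real, smooth, and bounded with all their derivatives, $\inf n_0>0$, and $\vartheta_0(0)=0$.
\item[(b)] For CH, $u_0$ is smooth and bounded with all its derivatives, and $\inf u_0>0$.
\item[(c)] For each small $\e$, the solution is smooth and bounded with all its derivatives on every strip $\R\times[0,t]$. No uniformity in $\e$ is required.
\end{itemize}
\end{assumptions}
Condition (c) holds, for instance, if $n_0,\vartheta_0'$, respectively $u_0$, are periodic or differ from constants by Schwartz functions.

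For NLS we put
\[
X=x,\qquad V_\pm=-\tfrac12\vartheta_0'\pm\sqrt{n_0},\qquad a(y,\lb)=\lb-V_-(y).
\]
For CH we use the Lagrangian coordinate $X$ given by $dX=\frac12\sqrt m\,(dx-u\,dt)$, $X(0,0)=0$, and we put
\[
V_+\Big(\tfrac12\int_0^x\sqrt{u_0}\Big)=\frac1{u_0(x)},\qquad a(y,\lb)=1.
\]
In both cases $b(y,\lb)=\lb-V_+(y)$. For $\Im\lb\geq0$ and real $\mu$, let
\[
p=\sqrt a\sqrt b,\qquad S_y(\lb)=\int_0^yp(s,\lb)ds,\qquad h_y=\Im S_y,\qquad \rho_y(\mu)=\int_0^y\Re p_\lb(s,\mu)ds .
\]
Roots are principal, and the last integrand is $0$ where $p^2\leq0$. The role of the $g$-function is played by the solution of the following problem, in which $X$ and $t>0$ are parameters. For CH the point $0$ is excluded from the real line.

\subsubsection*{Scalar problem for $S$}
\begin{itemize}
\item[(a)] $S$ is analytic in $\C^+$ and continuous up to the real line.
\item[(b)] There is a continuous real function $y(\mu)$ such that, on the real line,
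\begin{equation}\label{stair}
\Im S(\mu)=h_{y(\mu)}(\mu),\qquad \frac d{d\mu}\Re S(\mu)=\rho_{y(\mu)}(\mu),
\end{equation}
the latter in the sense of distributions.
\item[(c)] For NLS, $S=t\lb^2+X\lb+\frac12\vartheta+O(\lb^{-1})$ at infinity, for some real $\vartheta$. For CH, $S=X\lb^{1/2}+O(\lb^{-1/2})$ at infinity and $S=-it/\lb+\frac i2\bar x+O(\lb)$ at $0$, for some real $\bar x$.
\end{itemize}
A \emph{turning point} is a zero $E$ of $p(y(\mu),\mu)^2$. It is \emph{regular} if
\[
\liminf_{\mu\to E}\ |p(y(\mu),\mu)|^2/|\mu-E|>0 .
\]
We call $(X,t)$ regular if all its turning points are regular. The intervals where $p(y(\mu),\mu)^2$ is positive are the \emph{bands}, and those where it is negative are the \emph{gaps}.

\begin{theorem}\label{thm1}
The scalar problem has a solution for all $X\in\R$ and $t>0$. It is unique, up to an additive real constant for NLS. The regular set is open. For every $t>0$, the set of $X$ for which $(X,t)$ is not regular has Hausdorff dimension zero. At a regular point there are finitely many gaps. Their endpoints are continuous in $(X,t)$ and solve the Whitham equations in conservation form.
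\end{theorem}

At a regular point we list the gaps from left to right as $(E_{2j-1},E_{2j})$, $j=0,\dots,g$, with $E_{-1}=-\infty$ for CH. On the $j$-th gap, $S(\mu)-S_{y(\mu)}(\mu)$ is a real constant $\Omega_j$. For CH we have $\Omega_0=0$. For NLS we fix the free constant, and hence $\vartheta$, by requiring $\Omega_0=0$.

The Abel map $\A=(\A_1,\dots,\A_g)$ is analytic in $\C^+$ and real on gap $0$. It is determined by requiring that $2\Re\A_j$ is the harmonic measure, in the complement of the bands, of the bands between gaps $0$ and $j$. The period matrix $\tau_{jk}$ is the value of $2i\,\Im\A_j$ on gap $k$. Set
\[
\theta(w)=\sum_{k\in\mathbb Z^g}e^{\pi ik\cdot\tau k+2\pi ik\cdot w},\qquad Z=\frac{(\Omega_1,\dots,\Omega_g)}{\pi\e},\qquad F(w)=\frac{\theta(Z+w)}{\theta(w)},
\]
with $F=1$ if $g=0$.

\begin{theorem}\label{thm2}
Under Assumptions \ref{ass}, the following holds as $\e\to0$, uniformly for $(X,t)$ in compact subsets of the regular set. For NLS,
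\begin{equation}\label{bulkNLS}
\psi=\frac12\sum_{j=0}^g(E_{2j}-E_{2j-1})\ \frac{F(2\A(\infty))}{F(0)}\ e^{i\vartheta/\e}+O(\e^{1/2}).
\end{equation}
For CH, the position $x$ and the value $u$ at the point with coordinates $(X,t)$ satisfy
\begin{align}
&x=\bar x+\e\log\frac{\theta(Z-\A(0))}{\theta(Z+\A(0))}+O(\e^{3/2}),\label{bulkx}\\
&u=\sum_{j=0}^{2g}\frac{(-1)^j}{E_j}+2\,\partial_\lb\log\big[F(\A(\lb))F(-\A(\lb))\big]_{\lb=0}+O(\e^{1/2}).\label{bulku}
\end{align}
The map $X\mapsto\bar x$ is an increasing bi-Lipschitz bijection of $\R$.
\end{theorem}

We turn to the leading edge. The dispersionless equations are
\begin{equation}\label{hopf}
\partial_tr_\pm=B(r_\pm)\partial_Xr_\pm,\qquad r_\pm(X,0)=V_\pm(X).
\end{equation}
For NLS, $B(\lb)=\lb+\frac12(r_++r_-)$. For CH, only $r_+=1/u$ is present and $B(\lb)=-1/(\lb\sqrt{r_+})$. Let $P$ be the function $p$ with $V_\pm$ replaced by $r_\pm$. Then (\ref{hopf}) says that the form $P\,(dX+B\,dt)$ is closed.

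We say that $r_+$ has a \emph{generic gradient catastrophe} at $(X_c,t_c)$ if the following holds. The system (\ref{hopf}) has a smooth solution on $\R\times[0,t_c)$, with $\inf(r_+-r_-)>0$ for NLS. Near $(X_c,t_c)$ it is given by $X=\hat X(r_+,t)$, $r_-=\hat r(r_+,t)$. Here $\hat X$ and $\hat r$ are smooth near a point $(r_c,t_c)$, they keep the form closed, and
\[
\hat X_r=\hat X_{rr}=0,\qquad\hat X_{rrr}\neq0\qquad\mbox{at }(r_c,t_c).
\]
A catastrophe of $r_-$ reduces to this case by $x\mapsto-x$. Define the action along the multivalued profile at time $t$,
\begin{equation}\label{Phi}
\Phi(\mu)=\int_E^\mu P(r,t;\mu)\,\hat X_r(r,t)\,dr .
\end{equation}
We will show that for $t$ slightly larger than $t_c$ there are $E(t)<v(t)$, tending to $r_c$ as $t\to t_c$, such that
\begin{equation}\label{edge}
\Phi'(v)=\Phi''(v)=0,\qquad \Gamma:=\Phi'''(v)>0 .
\end{equation}
The leading edge is $X^-=\hat X(E,t)$. For NLS let $x^-=X^-$ and $\xi=x-x^-$. For CH let $x^-=\bar x(X^-,t)$ and $\xi=(x-x^-)/(2\sqrt E)$.

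\begin{theorem}\label{thm3}
Suppose that Assumptions \ref{ass} hold and that $r_+$ has a generic gradient catastrophe at time $t_c$. There is $t_1>t_c$ such that the following holds for fixed $t\in(t_c,t_1)$, uniformly for $x-x^-=O(\e^{2/3})$ as $\e\to0$. With $P$ and $P_\lb$ evaluated at $r=E$, $\lb=v$, put
\[
s=-\frac{2P_\lb\,\xi}{\Gamma^{1/3}\e^{2/3}},\qquad \Theta=2\Phi(v)-2P\xi .
\]
For CH,
\begin{equation}\label{edgeCH}
u(x,t)=\frac1E-\frac{4\e^{1/3}}{v^2\,\Gamma^{1/3}}\,q(s)\cos\frac\Theta\e+O(\e^{1/2}).
\end{equation}
For NLS,
\begin{multline}\label{edgeNLS}
\psi(x,t)\,e^{-i\vartheta(x,t)/\e}=\sqrt{n(x,t)}\\
+\frac{2\e^{1/3}}{\Gamma^{1/3}}\Big[q(s)\cos\frac\Theta\e+iP_\lb\,q(s)\sin\frac\Theta\e-\frac{i\sqrt n}P\int_s^\infty q^2\Big]+O(\e^{1/2}),
\end{multline}
where $n$ and $\vartheta$ are the density and the phase of the dispersionless solution, on the branch through $r=E$.
\end{theorem}

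\begin{remark}
The data need not be analytic or decay, and they may have any number of humps and flat parts. Before breaking, $y(\mu)$ is the starting point of the soliton or wave packet with spectral parameter $\mu$ that arrives at $(X,t)$; see Section \ref{sec:edge}.
\end{remark}

\begin{remark}
The prediction in \cite{CG} concerns a wider class of equations. Our proof needs a Lax pair and says nothing about non-integrable equations. We do not treat the trailing edge, and we do not claim that the error $O(\e^{1/2})$ is optimal.
\end{remark}

The idea of the proof is to study the transfer matrix of the Lax pair from $(y,0)$ to $(X,t)$, with a base point $y=y(\lb)$ chosen so that the matrix does not grow exponentially as $\e\to0$. Since $y(\lb)$ is not analytic, this matrix solves a $\db$-equation. Its coefficient involves only the initial data and $y(\lb)$.

Section \ref{sec:lax} recalls the Lax pairs. Section \ref{sec:S} solves the scalar problem, which is a version of the Lax-Levermore problem for data of arbitrary shape. There we borrow a quadratic barrier from the theory of obstacle problems \cite{Caf}, and the squaring argument of \cite{DKM}. Related generic regularity results for equilibrium measures are in \cite{CF}. Section \ref{sec:par} constructs parametrices. The treatment of non-analytic phases follows McLaughlin and Miller \cite{MM}, and the use of the Painlev\'e II model problem follows \cite{CK,CG}. Section \ref{sec:R} proves Theorems \ref{thm2} and \ref{thm3}.

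\section{Lax pairs and asymptotics for the Weyl solutions}\label{sec:lax}

We write $\sigma_1,\sigma_2,\sigma_3$ for the Pauli matrices, $\sigma_\pm=\frac12(\sigma_1\pm i\sigma_2)$, $\eta=\Im\lb$, and
\[
U=\begin{pmatrix}0&a\\-b&0\end{pmatrix},\qquad N_0=\begin{pmatrix}1&1\\i&-i\end{pmatrix},\qquad N(k)=k^{-\sigma_3/2}N_0,\qquad N=N(\sqrt b/\sqrt a).
\]
Then $UN=N\,ip\sigma_3$ and $\sigma_3N=N\sigma_1$. For each equation we define a transfer matrix $T(y,\lb)$ from $(y,0)$ to $(X,t)$. It is analytic in $\lb$ (for $\lb\ne0$ in the CH case), real for real $\lb$, has determinant $1$, and satisfies
\begin{equation}\label{Ty}
\e\,\partial_yT=-TU^\e .
\end{equation}
Here $U^\e=U$ for NLS, and $U^\e=U+O(\e^2)\sigma_-$ for CH, locally uniformly in $y$.

The Weyl solutions are the solutions of the $x$-equation that decay at $+\infty$ and at $-\infty$. The $t$-equation preserves them because its coefficients are bounded. The expansions below are standard and follow from the contraction principle for the Riccati equation. Unless stated otherwise, $\e$ is fixed in this section.

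\subsection{The NLS equation}

The Lax pair is
\begin{align*}
&\e f_x=(i\lb\sigma_3+Q)f,\qquad Q=i\psi\sigma_--i\bar\psi\sigma_+,\\
&\e f_t=\big(i\lb^2\sigma_3+\lb Q+\tfrac i2\sigma_3(Q^2-\e Q_x)\big)f .
\end{align*}
We let $T$ map $N_0e^{i\vartheta_0(y)\sigma_3/2\e}f(y,0)$ to $N_0e^{i\vartheta\sigma_3/2\e}f(x,t)$, where $\vartheta$ is the constant in the scalar problem. As $\lb\to\infty$ along a ray in $\C^+$, the matrix of Weyl solutions is $\mathcal Me^{\mathcal D/\e}$, where $\mathcal D$ is diagonal and, uniformly on $\R\times[0,t]$,
\begin{equation}\label{weylNLS}
\begin{aligned}
&\mathcal M=I+\frac{\bar\psi\sigma_++\psi\sigma_-}{2\lb}+O(\lb^{-2}),\\
&\mathcal D_x=i\Big(\lb-\frac{|\psi|^2}{2\lb}\Big)\sigma_3+O(\lb^{-2}),\qquad \mathcal D_t=i\lb^2\sigma_3+O(\lb^{-1}).
\end{aligned}
\end{equation}

\subsection{The CH equation}

For small $\e$, $m$ has a positive lower bound on each strip. The Lax pair is
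\[
4\e^2f_{xx}=(1-\lb m)f,\qquad f_t=-(u+2/\lb)f_x+\tfrac12u_xf .
\]
In the coordinates $(X,t)$, the Liouville transformation $\varphi=m^{1/4}f$ \cite{Con} gives
\begin{equation}\label{laxCH}
\e^2\varphi_{XX}=(V^\e-\lb)\varphi,\qquad \varphi_t=-\lb^{-1}\big(\sqrt m\,\varphi_X-\tfrac12(\sqrt m)_X\varphi\big),
\end{equation}
with $V^\e=1/m+\e^2m^{-1/4}(m^{1/4})_{XX}$. At $t=0$, $V^\e=V_++O(\e^2)$ locally uniformly. We let $T$ be the transfer matrix for the vector $(\varphi,\e\varphi_X)$. The generator of the $t$-equation is a multiple of $\sigma_-$ plus $O(\lb^{-1})$. Hence, as $\lb\to\infty$ in any direction,
\begin{equation}\label{TinfCH}
T(y,\lb)=I+O(1)\sigma_-+O(\lb^{-1})\qquad\mbox{if }y=X+O(\lb^{-1}).
\end{equation}

For $\lb$ in a small fixed disk around $0$, let $\mathcal W(X,t,\lb)$ be the matrix whose columns correspond to the Weyl solutions $\varphi_+,\varphi_-$. We normalize both solutions to equal $e^{-\pi i/4}(1/m-\lb)^{-1/4}$ at $X=t=0$. At $t=0$ there are no turning points for such $\lb$, so as $\e\to0$,
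\begin{equation}\label{W0}
\mathcal W(y,0,\lb)=N\,(I+O(\e))\,e^{iS_y\sigma_3/\e}\qquad\mbox{for bounded }y .
\end{equation}
For fixed $\e$ and $\lb\to0$ we have $2\e\,\partial_x\log f_\pm=\mp1+\frac\lb2(\pm u+\e u_x)+O(\lb^2)$. The $t$-equation then gives $\partial_t\log f_\pm=\pm1/(\e\lb)+O(\lb)$. Therefore
\begin{equation}\label{weylCH}
\varphi_\pm=e^{-\pi i/4}m^{1/4}e^{\pm\frac1\e(\frac t\lb-\frac x2)+O(\lb)},\qquad \frac{\varphi_+\varphi_-}{\det\mathcal W}=\frac{\sqrt m}2\Big(1+\frac{\lb u}2+O(\lb^2)\Big).
\end{equation}

\section{Construction of the function $S$}\label{sec:S}

\subsection{Existence and uniqueness}

Fix an interval $\mathcal I=[l_-,l_+]$ whose interior contains the closures of the ranges of $V_\pm$, with $l_->0$ for CH. Let $\mathcal B=\R\setminus(l_-,l_+)$ for NLS and $\mathcal B=[l_+,\infty)$ for CH. We extend $h=\Im S$ and $h_y$ evenly in $\eta$. We say that such a function has \emph{density} $\rho$ if its Laplacian is the measure $2\rho(\mu)d\mu$ on the real line.

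The function $h_y$ has density $\rho_y\in L^{3/2}_{\rm loc}$, and both are nondecreasing in $y$. For almost every $\mu$, the sum $h_y(\mu)+\rho_y(\mu)$ is continuous and strictly increasing in $y$. On bounded sets,
\begin{equation}\label{sep}
h_{c'}-h_c\geq c_0(c'-c)|\eta|\qquad\mbox{for }c'>c,
\end{equation}
where $c_0$ denotes a positive constant. Condition (\ref{stair}) says that $h$ has a density $\rho$ and that $(h(\mu),\rho(\mu))$ lies on the monotone curve $y\mapsto(h_y(\mu),\rho_y(\mu))$.

We use the following \emph{comparison principle}. Suppose that $h-\tilde h$ is continuous on $\C$, harmonic off $\mathcal I\cup\mathcal B$, and vanishes on $\mathcal B$ and at infinity. If $\rho\geq\tilde\rho$ almost everywhere on $\mathcal I\cap\{h>\tilde h\}$, then $(h-\tilde h)_+$ is subharmonic, and so $h\leq\tilde h$. This proves uniqueness, even if (\ref{stair}) is only required almost everywhere and $y$ is not assumed continuous.

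As barriers we take $\beta_\pm(X,t)=\Im[(X+tB_\pm)P_\pm]$, where
\begin{align*}
&P_-=B_-=\lb,\quad P_+=\sqrt{\lb-l_-}\sqrt{\lb-l_+},\quad B_+=\lb+\tfrac12(l_-+l_+)&&\mbox{for NLS},\\
&P_\pm=\sqrt{\lb-l_\pm},\quad B_\pm=-1/(\lb\sqrt{l_\pm})&&\mbox{for CH}.
\end{align*}
Both vanish on $\mathcal B$ and have the singular behavior required of $h$. If $X\geq C_*t\geq0$ with $C_*$ large, then on $\mathcal I$ the function $\beta_-$ vanishes and has nonnegative density, while $\beta_+$ is nonnegative and has zero density. By comparison, solutions satisfy
\begin{equation}\label{bar}
\beta_-(X',t')\leq h(X+X',t+t')-h(X,t)\leq\beta_+(X',t')\qquad\mbox{for }X'\geq C_*t'\geq0 .
\end{equation}
This includes $t=0$, where $h=h_X$. In particular $h$ is locally Lipschitz in $(X,t)$. For CH, evaluating (\ref{bar}) at $\lb=0$ shows that $X\mapsto\bar x$ is increasing and bi-Lipschitz.

\begin{lemma}\label{rect}
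Let $D$ be continuous on a rectangle, harmonic off the real line, and subharmonic where it is positive. Let $K>0$ and $\mu_1\in\R$. If $D\leq K\,\Re(\lb-\mu_1)^2$ on the boundary, then the same holds inside.
\end{lemma}
\begin{proof}
The difference of the two sides is subharmonic near every point where it is positive.
\end{proof}

To construct $h$, fix $L>|X|+C_*t$. Let $\mathcal G\rho$ be the Green potential in $\C\setminus\mathcal B$ with density $-\rho$ on $\mathcal I$. Truncate the monotone curve to $|y|\leq L$, and continue it at both ends by half-lines on which $\rho$ is constant. The result is the subdifferential of a convex function $\mathcal J(\mu,\cdot)$ on $[\rho_{-L}(\mu),\rho_L(\mu)]$, which we normalize by $\mathcal J(\mu,0)=0$. The convex functional
\[
\int_{\mathcal I}\Big(\tfrac12\rho\,\mathcal G\rho-\beta_+(X,t)\rho+\mathcal J(\mu,\rho)\Big)d\mu
\]
is norm continuous on the weakly compact convex set $\{\rho_{-L}\leq\rho\leq\rho_L\}\subset L^{3/2}(\mathcal I)$, so it has a minimizer $\rho$. Put $h=\beta_+(X,t)-\mathcal G\rho$. The variational inequality says that $(h,\rho)$ lies on the modified curve for almost every $\mu\in\mathcal I$.

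We show that the added half-lines are not used if $L$ is large. By comparison,
\[
\beta_-(C_*t,t)\leq h-h_{X-C_*t}\leq\beta_+(C_*t,t).
\]
The first inequality gives $h\geq h_{-L}$ on $\mathcal I$. For $\mu_1\in\mathcal I$, apply Lemma \ref{rect} to $h-h_L$ on the rectangle $|\Re\lb-\mu_1|\leq\delta$, $|\eta|\leq\delta/2$, with $\delta$ small. The second inequality gives the hypothesis on the vertical sides for a large $K$ independent of $L$. By (\ref{sep}), the hypothesis then holds on the horizontal sides for large $L$. Thus $h\leq h_L$ on $\mathcal I$.

So (\ref{stair}) holds almost everywhere on $\mathcal I$, with $|y|\leq L$, and $L$ can be chosen locally uniformly in $(X,t)$. Outside $\mathcal I$ and near its endpoints, one equation in (\ref{stair}) is trivial and the other defines a smooth function $y$. We obtain $S$ by harmonic conjugation. It is continuous up to the real line because $\rho\in L^{3/2}$. By reflection, the expansions in condition (c) are convergent Laurent series in $\lb$ or $\lb^{1/2}$.

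\subsection{Continuity of $y$}

Put $D_c=h-h_c$ and $\varrho_c=\rho-\rho_c$. On the real line both have the sign of $y-c$ or vanish. Hence $D_c$ and $-D_c$ are subharmonic where they are positive. Also $\partial_\eta D_c(\mu+i0)=\varrho_c(\mu)$ almost everywhere. So there is a set of full measure in $\mathcal I$ such that, for $\mu$ in this set and rational $c$,
\begin{equation}\label{vert}
\pm(y(\mu)-c)>0\quad\Longrightarrow\quad\pm D_c(\mu+i\eta)>0\ \mbox{ for small }\eta>0 .
\end{equation}

\begin{lemma}\label{uni}
On this set, $y$ is nondecreasing up to some point and nonincreasing after it.
\end{lemma}
\begin{proof}
Otherwise there are $\mu_1<\mu_2<\mu_3$ and a rational $c\neq X$ such that $y-c$ has the signs $+,-,+$ at these points. Take a large upper half-disk, and for CH remove from it a small half-disk around $0$. By (\ref{vert}), the maximum principle, and evenness, each $\mu_j$ is joined inside this domain to a boundary semicircle by a path on which $D_c$ keeps its sign. Paths of opposite signs cannot cross.

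For NLS, $D_c$ changes sign once on the large semicircle and is positive at its right end. So the paths from $\mu_1$ and $\mu_2$ must cross.

For CH, $D_c$ changes sign once on the small semicircle and is negative at its right end. On the large semicircle it has the sign of $X-c$. If $c<X$, the path from $\mu_2$ cuts $\mu_1$ off from both positive arcs. If $c>X$, the paths from $\mu_1$ and $\mu_3$ cut $\mu_2$ off from both negative arcs. Each case is a contradiction.
\end{proof}

Near the interior of $\mathcal I$ we can write, with $H_c$ even and harmonic,
\begin{equation}\label{pot}
D_c(\lb)=\frac1\pi\int_{\mathcal I}\log|\lb-\mu|\,\varrho_c(\mu)d\mu+H_c(\lb).
\end{equation}

\begin{lemma}\label{key}
The function $y$ is continuous in $(\mu,X,t)$. If $E$ is interior to $\mathcal I$ and $c=y(E)$, then
\begin{equation}\label{dini}
\int_{\mathcal I}\frac{|\varrho_c(\mu)|}{|\mu-E|}d\mu<\infty,\qquad \frac{D_c(E+r\omega)}r\to A\,\Re\omega\quad\mbox{as }r\searrow0,
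\end{equation}
for some real $A$. The limit holds at $\omega=i$ and in $L^1_{\rm loc}(\R)$.
\end{lemma}
\begin{proof}
Suppose first that $c$ is any number such that, near $E$, $y\leq c$ on the left and $y\geq c$ on the right. Take $E=0$. By (\ref{pot}), for a small fixed $\delta$,
\[
0\leq D_c(r)-D_c(-r)=-\frac1\pi\int_{-\delta}^{\delta}\log\Big|\frac{|\mu|+r}{|\mu|-r}\Big|\,|\varrho_c|\,d\mu+O(r).
\]
Dividing by $r$ and using Fatou's lemma gives the first claim in (\ref{dini}). The kernel $\frac\mu r\log|1-r\omega/\mu|$ tends to $-\Re\omega$, and it is bounded at $\omega=i$ and in $L^1_{\rm loc}(d\omega)$. Since $D_c(E)=0$, dominated convergence gives the second claim, with
\[
A=H_c'(E)+\frac1\pi\int_{\mathcal I}\frac{\varrho_c(\mu)}{E-\mu}d\mu .
\]
The same argument works if the two sides are exchanged.

By Lemma \ref{uni}, $y$ has one-sided limits. If they differed at $E$, we could apply the above to two values $c<c'$ between them. This would give $(h_{c'}-h_c)(E+ir)=o(r)$, contradicting (\ref{sep}). So $y$ has a continuous representative.

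It remains to prove (\ref{dini}) at a strict maximum $E$ of $y$. For $c'$ slightly below $c=y(E)$, the set $\{y>c'\}$ is a small interval $(\mu_1,\mu_2)$. The constants $A$ at its endpoints satisfy $A_1\geq0\geq A_2$. Subtracting their formulas gives
\[
\frac1\pi\int_{\mathcal I}\frac{|\varrho_{c'}|\,d\mu}{|\mu-\mu_1||\mu-\mu_2|}\leq-\frac{H_{c'}'(\mu_2)-H_{c'}'(\mu_1)}{\mu_2-\mu_1}\leq C .
\]
Letting $c'\to c$, Fatou's lemma gives the first claim in (\ref{dini}), and the second follows as before.

Finally we prove joint continuity. Suppose that $y<c<c'$ near $\mu_0$, with $c'$ rational. Then $D_c\leq0$ and $\varrho_c\leq0$ on an interval, so (\ref{pot}) gives $D_c\leq C\eta^2$ nearby. By (\ref{sep}), $D_{c'}\leq-2\eta^2$ on a thin rectangle around $\mu_0$. Thus $D_{c'}<\Re(\lb-\mu_1)^2$ on its boundary for $\mu_1$ near $\mu_0$, and this persists for nearby $(X,t)$. Lemma \ref{rect} and (\ref{vert}) give $y(\mu_1)\leq c'$ for these $(X,t)$. The lower bound is symmetric.
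\end{proof}

\subsection{Behavior near the turning points}\label{sec:tp}

Let $E$ be a turning point, and put $c=y(E)$ and $z=\lb-E$. The substitutions
\[
(\lb,a,b,S)\mapsto(-\bar\lb,-\bar b,-\bar a,-\bar S),\qquad (y,S)\mapsto(-y,-S)
\]
preserve the form of the local problem. On matrices they act by $M\mapsto\sigma_1\bar M\sigma_1$ and $M\mapsto\sigma_3M\sigma_3$. We may also rescale $y$ and conjugate by a constant diagonal matrix. In all local arguments we therefore assume that
\[
E=V(c)\ \mbox{ with }V=V_+,\qquad a(c,E)=1,\qquad \alpha:=V'(c)\geq0 .
\]

\begin{proposition}\label{tp}
Every turning point with $\alpha=0$ is regular. Near a regular turning point there is, for nearby $(X,t)$, exactly one turning point, and it is regular. It satisfies
\begin{equation}\label{exp}
S-S_c=\Omega+\kappa z^{3/2}+O(|z|^{5/2}),\qquad\Omega\in\R,
\end{equation}
and it is of one of two types:
\begin{itemize}
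\item[$(+)$] There is a gap on the left and a band on the right, $(S-S_c-\Omega)/z^{3/2}$ is real analytic in a fixed disk, and $\nu:=1-\frac32\alpha\kappa>0$.
\item[$(-)$] There is a band on the left and a gap on the right, $\alpha>0$, and $\kappa=\frac2{3\alpha}(1+i\nu)$ with $\nu>0$.
\end{itemize}
The numbers $\kappa,\nu,1/\nu$ and the constant in (\ref{exp}) are locally bounded in $(X,t)$.
\end{proposition}

\begin{proof}
\emph{The case $\alpha>0$.} We call a function \emph{flat} if all its derivatives are $O(\eta^k)$ for every $k$, and \emph{almost analytic} if its $\db$-derivative is flat. Fix $c_-<c<c_+$ close to $c$. For $y\in[c_-,c_+]$ and real $\mu$ near $E$, define the Langer variable $\zeta$ by
\[
\tfrac23\zeta(y,\mu)^{3/2}=\int_y^{V^{-1}(\mu)}p(s,\mu)ds .
\]
Then $\zeta/b$ is smooth and positive. Extend $\zeta/b$ almost analytically in $\lb$, and put $J=\frac23\zeta(c_-,\lb)^{3/2}$. The identity $\zeta^{1/2}\zeta_y=-p$ persists up to a flat error, so
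\begin{equation}\label{langer}
S-S_y=\phi+\tfrac23\zeta^{3/2}+\mbox{flat},\qquad \phi:=S-S_{c_-}-J .
\end{equation}
Write $\zeta_\pm$ for the positive and negative parts of $\zeta(y(\mu),\mu)$. Then (\ref{stair}) becomes
\begin{equation}\label{sig}
\Im\phi=\tfrac23\zeta_-^{3/2}\geq0,\qquad \Re\phi'=-\zeta_\lb\,\zeta_+^{1/2}\leq0 .
\end{equation}
By Lemma \ref{key}, this holds on a fixed interval for all nearby $(X,t)$.

Since $\Re\phi'$ is bounded, $\partial\phi$ attains its boundary values in $L^2_{\rm loc}$. Moreover $\Im\phi'=0$ almost everywhere on $\{\Im\phi=0\}$. So $\Q=(\partial\phi)^2$ has real boundary values, and we extend it by reflection. The function $\db\Q=-2\,\partial\phi\ \db\partial J$ is flat, because derivatives of $\phi$ grow at most like powers of $1/\eta$. Hence $\Q$ is smooth and almost analytic.

Furthermore, $\Q$ is Lipschitz in $(X,t)$ in every $C^k$ norm. Indeed, let $(X,t)$ change by $\Delta$. By (\ref{bar}), $\db\Q$ changes by $O(\Delta)$ in $C^k$, and $\Q$ changes by $O(\Delta/\eta^2)$. After subtracting a Cauchy transform, the change is holomorphic and $O(\Delta/\eta^2)$. Multiplying it by $(z^2-\delta^2)^2$ and using the maximum principle on $|z|\le\delta$ shows that it is $O(\Delta)$ near $E$.

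Where $\Q>0$, (\ref{sig}) shows that we are in a band. Where $\Q<0$, the nonnegative function $\Im\phi$ is strictly monotone, hence positive, and we are in a gap. Thus $\Q(E)=0$. If also $\Q'(E)=0$, then (\ref{sig}) gives $\zeta_\pm=O(|z|^{4/3})$, and $E$ is not regular. If $\Q'(E)\neq0$, the zero persists and separates a band from a gap. Taking the square root, with the sign dictated by (\ref{sig}), we get
\[
\phi=\Omega-\frac{2\nu}{3\alpha}z^{3/2}+O(|z|^{5/2})\qquad\mbox{or}\qquad\phi=\Omega+\frac{2i\nu}{3\alpha}z^{3/2}+O(|z|^{5/2}),
\]
with $\nu=\alpha|\Q'(E)|^{1/2}$. By (\ref{sig}), $E$ is regular. Since $\zeta(c,\lb)=\alpha^{-2/3}z+O(z^2)$, we obtain (\ref{exp}). In the first case, monotonicity of $V$ gives $D_c=0$ on the right and $\varrho_c=0$ on the left, and analyticity follows by reflection.

\medskip

\emph{The case $\alpha=0$.} Now $|V(s)-E|\leq C(s-c)^2$. For small $r>0$ this implies
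\[
|\varrho_c(E+r)|\geq c_0\min\Big(1,\frac{|y(E+r)-c|}{\sqrt r}\Big),\qquad \frac{|D_c(E-r)|}r\geq c_0\min\Big(1,\frac{|y(E-r)-c|}{\sqrt r}\Big).
\]
Near $E$, $|y-c|$ is monotone on each side. So the first inequality and (\ref{dini}) give $y(E+r)-c=o(\sqrt r)$. Then $D_c$ vanishes just to the right of $E$, and $A=0$. The second inequality and (\ref{dini}) now give $y(E-r)-c=o(\sqrt r)$. Thus $V(y(\mu))-E=o(|\mu-E|)$, so $E$ is regular and $p^2$ changes sign there.

Let $(X_n,t_n)\to(X,t)$. By Lemma \ref{key} there are turning points $E_n\to E$, with $c_n=y_n(E_n)\to c$. Put $z=\lb-E_n$, and let $M(r)$ be the maximum of $|V(y_n(\mu))-E_n|$ over $|\mu-E_n|\leq r$. Fix a small $\delta$ and then a small $r_0$. Let $r_n$ be the largest $r\in[0,r_0]$ with $M(r)\geq\delta r$. Then $r_n\to0$ and $M(r_n)=\delta r_n$. We claim that $r_n=0$ for large $n$.

Suppose $r_n>0$, and let $\omega$ be the oscillation of $y_n$ on $[E_n-r_n,E_n+r_n]$. For real $z$ with $\delta r_n<|z|\leq r_0$ we have $M(|z|)<|z|$. So $D_{c_n}=0$ for such $z>0$, and $\varrho_{c_n}=0$ for such $z<0$. For a suitable real $\Omega$, the function $f=(S-S_{c_n}-\Omega)/z^{1/2}$ is therefore real at these points. For real $|z|\leq\delta r_n$ its numerator is $O(\omega\sqrt{\delta r_n})$, so $\int|\Im f|\,d\mu=O(\omega\delta r_n)$. Subtracting the Cauchy transform of $\Im f$ leaves a function that is analytic and uniformly bounded for $|z|<r_0$. Hence, for some real $f_0$,
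\[
|f-f_0|\leq C_1r_n+C\delta\omega\qquad\mbox{for }r_n/2\leq|z|\leq2r_n,
\]
with $C$ independent of $\delta$. On the same annulus, $p(s,\lb)/z^{1/2}=1+O(\delta)$ for $s$ in the range of $y_n$ on $[E_n-r_n,E_n+r_n]$. Both functions are analytic there and real on the real line. So on the circle $|z|=r_n$, for such $s$,
\[
\big|D_s-(f_0-s+c_n)\,\Im z^{1/2}\big|\leq C(C_1r_n+\delta\omega)\,\Im z^{1/2}.
\]
If $s$ is rational and interior to the range, then $D_s$ takes both signs on the circle, by (\ref{vert}) and the maximum principle. It follows that $\omega\leq2C(C_1r_n+\delta\omega)$, and so $\omega=O(r_n)$ if $\delta$ is small. Since $V'(c)=0$, this gives $\delta r_n=M(r_n)=o(r_n)$, a contradiction.

Thus $r_n=0$, the turning point is unique and regular, and $f$ is analytic and bounded for $|z|<r_0$. Since $D_{c_n}(E_n-r)=o(\sqrt r)$, $f$ vanishes at $z=0$. This is type $(+)$, with $\nu\to1$.
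\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Lemma \ref{key} and Proposition \ref{tp} show that the regular set is open, and that on it the turning points are finite in number and continuous. By (\ref{bar}), the difference quotients of $h$ in $X$ and $t$ are locally bounded and have prescribed singularities. At a regular point, any limit of them is harmonic off the bands and vanishes on the bands, which determines it uniquely. So $\partial_XS'\,d\lb$ and $\partial_tS'\,d\lb$ are the quasi-momentum and quasi-energy differentials of the hyperelliptic curve with branch points $E_j$. The equality of mixed derivatives, in the sense of distributions, is the conservation form of the Whitham equations \cite{FFM}.

Now fix $t$. The pairs $(X,E)$ in which $E$ is a non-regular turning point are covered by countably many neighborhoods in which $\Q$ is defined. In one of them, let $\mathcal Z_n$ be the set of such pairs for which $\Q$ vanishes at $E$ to order exactly $n$, where $2\leq n\leq\infty$. Take $(X_1,E_1),(X_2,E_2)\in\mathcal Z_n$ and $r>|E_1-E_2|$. Since $\Im\phi_j(E_j)=0$, we have $\Im\phi_j(E_1+ir)=O(r^{1+n/2})$ for $j=1,2$. By (\ref{bar}), these two numbers differ by at least $c_0|X_1-X_2|r$. Hence
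\begin{equation}\label{clean}
|X_1-X_2|\leq C|E_1-E_2|^{n/2}.
\end{equation}

For $n=\infty$ this holds with every finite exponent. So the projection of $\mathcal Z_\infty$ to the $X$-axis has Hausdorff dimension zero.

For $3\leq n<\infty$, $E_j$ is a simple zero of $\Q^{(n-1)}$. By the Lipschitz dependence of $\Q$ on $X$, we have $|E_1-E_2|\leq C|X_1-X_2|$ if the second pair is close to the first. With (\ref{clean}), this shows that $\mathcal Z_n$ is discrete.

For $n=2$, the inequality $\Re\phi'\leq0$ forces $\Q''(E)<0$. If the second pair is close to the first, then $\Q\leq0$, and so $\Re\phi'=0$, on a common interval. The difference $\Im(\phi_2-\phi_1)$ is harmonic across it. If $X_1\neq X_2$, this difference has one strict sign there by (\ref{bar}). This is incompatible with $\Im\phi_j\geq0$ and $\Im\phi_j(E_j)=0$. So $X$ is locally constant on $\mathcal Z_2$.

Thus each $\mathcal Z_n$ with $n<\infty$ has a countable projection, and the theorem follows. \qed

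\subsection{The function $S$ near the leading edge}\label{sec:edge}

Assume the hypotheses of Theorem \ref{thm3}. We glue a neighborhood of $(r_c,t_c)$ in the $(r,t)$-plane to $\R\times[0,t_c)$, and on this surface we define
\[
\tilde S(\lb)=\int_{(0,0)}P\,(dX+B\,dt).
\]
This function satisfies conditions (a) and (c) of the scalar problem. For NLS, $\vartheta$ is the dispersionless phase. For CH, $d\bar x=2\sqrt{r_+}\,dX+dt/r_+$.

\begin{proposition}\label{propedge}
For $t-t_c>0$ small, (\ref{edge}) has a solution $E<v$ with $\hat X_r(E,t)>0$. At the point $(E,t)$ we have $\tilde S=S(\cdot\,;X^-,t)$, and the turning points are $v$ and $r_\pm$. For $X$ near $X^-$, the function $\tilde S$ on this branch has expansions of type $(+)$ at $r_\pm(X,t)$, uniformly in $X$ and with $\Omega=0$.
\end{proposition}
\begin{proof}
Closedness of the form gives $\hat X_t=-B(r)$ and, for NLS, $\hat r_t\hat X_r+(r-\hat r)\hat r_r=0$. It follows that $\hat X_{rt}<0$ at $(r_c,t_c)$. Since the solution is smooth for $t<t_c$, we have $\hat X_{rrr}>0$. Also $V_+'>0$ at the foot of the breaking characteristic, because the sign of $\partial_Xr_+$ is preserved along it.

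The substitution $r=E+\sigma(\mu-E)$ in (\ref{Phi}) gives
\[
\Phi'(\mu)=(\mu-E)^{1/2}\Lambda(\mu),\qquad \Lambda(\mu)=\int_0^1k(r,t,\mu)\,\hat X_r(r,t)\frac{d\sigma}{\sqrt{1-\sigma}},
\]
with $k$ smooth and positive. So $\Lambda''>0$ when $\mu,E$ are near $r_c$ and $t$ is near $t_c$. Put $\delta^2=2|\hat X_{rt}|(t-t_c)/\hat X_{rrr}$, $E=r_c+\delta e$, and $\mu=E+\delta z$. Then $\Lambda/\delta^2$ is smooth in $(\delta,e,z)$, and at $\delta=0$ it is a positive multiple of
\[
e^2+\tfrac43ez+\tfrac8{15}z^2-1 .
\]
The equations $\Lambda=\Lambda'=0$ have the nondegenerate solution $e=-\sqrt6$, $z=\frac54\sqrt6$. The implicit function theorem gives (\ref{edge}). We have $\hat X_r(E,t)>0$ because $e^2>1$, and $\Lambda(\mu)>0$ for $\mu\neq v$ near $r_c$ by convexity.

On a characteristic carrying the value $E$, the form equals $P\,(B(\lb)-B(E))\,dt$. So, with $c$ the foot of the characteristic,
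\begin{equation}\label{slit}
\tilde S-S_c=(\lb-E)^{3/2}\times\mbox{(real analytic function)}.
\end{equation}
Define $\phi$ by (\ref{langer}) with $S=\tilde S$. By (\ref{slit}), $\phi(\mu)$ vanishes on the characteristic $r=\mu$. Integrating the form at fixed $t$ gives $\phi=-\Phi$. Since $\Lambda\geq0$ is small, the equations (\ref{sig}) can be solved for $y(\mu)$ on a fixed interval around $r_c$. The turning points there are $E$ and $v$.

For the remaining $\mu\in\mathcal I$, consider the rays
\[
dX=-B\,dt\quad\mbox{where }P^2\leq0,\qquad dX=-(B+B_\lb P/P_\lb)\,dt\quad\mbox{where }P^2\geq0 .
\]
Along them, $\Im\tilde S(\mu)$ and $\partial_\mu\Re\tilde S(\mu)$ are constant. Both direction fields are smooth, and on $\{P=0\}$ they are characteristic. So a ray that starts in $\{P\neq0\}$ stays there. For $\mu\neq r_+$, the explicit formulas show that the ray speed differs from $-B(r_+)$. Near $(r_c,t_c)$ the rays therefore satisfy $dt/dr=k_1\hat X_r$, with $k_1$ and $1/k_1$ bounded. The ray through $(r_c,t_c)$ enters $\{t<t_c\}$, and by compactness so do the rays through nearby points, for all the $\mu$ in question. From there they continue back to a point $(y(\mu),0)$. This proves (\ref{stair}), and $\mu$ is a turning point only if $\mu=r_-$. By uniqueness, $\tilde S=S$.

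Finally, (\ref{slit}) holds at both $r_+$ and $r_-$, after the normalizations of Section \ref{sec:tp}, and $c$ depends smoothly on $X$ near $X^-$. Differentiating (\ref{slit}) in $X$ gives $P=\nu\,c_Xz^{1/2}+O(z^{3/2})$, so $\nu\neq0$. At $X^-$, Proposition \ref{tp} then gives $\nu>0$, and this persists nearby.
\end{proof}

In the setting of Theorem \ref{thm3} we use $\tilde S$ in place of $S$ from now on, on both sides of $X^-$, and we drop the tilde. Since $\partial_X\tilde S=P$ is real on the bands and imaginary on the gap, (\ref{stair}) remains solvable outside any fixed neighborhood of $v$ when $X$ is close to $X^-$. We regard $v$ as a point of a band, so $g=0$.

\section{Asymptotic analysis of the transfer matrix}\label{sec:par}

All estimates in this section are uniform, either for $(X,t)$ in a compact subset of the regular set, or for $X-X^-=O(\e^{2/3})$. Let $d(\lb)$ be the distance from $\lb$ to the finite $E_j$. Until they are treated separately, we exclude small fixed disks around $0$ (for CH) and around $v$ (at the leading edge).

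\subsection{The base point and the $\db$-equation}

Put $G(y,\lb)=S(\lb)-S_y(\lb)$. For $\lb\in\C^+$, define $y(\lb)$ by
\[
\Im G(y(\lb),\lb)=0 .
\]
This equation has a unique solution, smooth in $\lb$, because $\inf_s\Im p(s,\lb)>0$.

\begin{lemma}\label{base}
The function $y(\lb)$ is Lipschitz up to the real line, where it equals $y(\mu)$. Near each $E_j$ we have $|p(y(\lb),\lb)|^2\asymp d$. For CH, $y=X+O(|\lb|^{-1})$ and $\nabla y=O(|\lb|^{-2})$ at infinity.
\end{lemma}
\begin{proof}
Near a point $\mu$ of a gap, and for $c$ near $y(\mu)$, $D_c$ is harmonic across the real line. Near a point of a band, $D_c$ vanishes on the real line, so $D_c/\eta$ is smooth. In both cases the $c$-derivative is negative and the implicit function theorem applies. At infinity we argue in the same way, after dividing the Laurent expansions by $\Im\lb$ for NLS and by $\Im\lb^{1/2}$ for CH.

Near a turning point of type $(\pm)$, put
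\begin{equation}\label{G0}
z_0=z-\alpha(y-c),\qquad z_1=\pm\nu^{2/3}z,\qquad G_0=\kappa z^{3/2}-\int_0^{y-c}(z-\alpha s)^{1/2}ds .
\end{equation}
For type $(-)$ we take $\arg z_1\in[-\pi,0]$. If $\alpha>0$, then $G_0=\frac2{3\alpha}(z_0^{3/2}\mp z_1^{3/2})$. By (\ref{exp}),
\begin{equation}\label{GG0}
G=\Omega+G_0+O(|z|^{5/2})\qquad\mbox{if }y-c=O(|z|).
\end{equation}
The equation $\Im G_0=0$ is homogeneous in $(y-c,z)$, so we consider it on $|z|=1$. If $\alpha=0$, its solution is $y-c=\kappa(2\Re z+|z|)$. If $\alpha>0$, it has the simple root $z_0=-\nu^{2/3}$ at the gap end of the semicircle. After division by $\eta$, it has the simple root $z_0=\nu^2$ at the band end.

Near these two roots, the rescaled function $\Im G$ extends harmonically by even and odd reflection, respectively. For type $(+)$ this follows from the analyticity in Proposition \ref{tp}, and for type $(-)$ from the monotonicity of $V$. So the rescaled equations converge in $C^1$ on the closed semicircle, and so do their solutions. This proves the lemma. Uniformity follows by applying the argument along convergent sequences of parameters.
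\end{proof}

The proof also shows that $|z_0|\asymp|z|$ at $y=y(\lb)$, and that $\arg z_0$ is small exactly when $|\arg z_1|$ is small.

From now on we evaluate $T$, $N$, $G$, and $U^\e$ at $y=y(\lb)$. By (\ref{Ty}),
\[
\mathcal LT=0,\qquad\mbox{where}\quad\mathcal LM:=\db M+\e^{-1}(\db y)\,MU^\e .
\]
We will construct an invertible, locally Lipschitz approximation $\tilde T$ that is real on the real line. Then $R=T\tilde T^{-1}$ extends continuously by $R(\bar\lb)=\overline{R(\lb)}$, and
\begin{equation}\label{dbR}
\db R=R\,\Pi W\Pi^{-1},\qquad W:=-\Pi^{-1}(\mathcal L\tilde T)\tilde T^{-1}\Pi .
\end{equation}
Here $\Pi$ is the matrix defined next, and $\Pi$ and $W$ are extended by the same reflection. Local parametrices are glued to the outside one with real cutoffs $\chi$, using
\begin{equation}\label{glue}
\mathcal L\big(\chi\tilde T_{\rm in}+(1-\chi)\tilde T_{\rm out}\big)=\chi\mathcal L\tilde T_{\rm in}+(1-\chi)\mathcal L\tilde T_{\rm out}+\db\chi\,(\tilde T_{\rm in}-\tilde T_{\rm out}).
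\end{equation}

\subsection{Outside parametrix}

\subsubsection*{RH problem for $\Pi$}
\begin{itemize}
\item[(a)] $\Pi$ is analytic in $\C^+$, continuous up to the real line away from the $E_j$, and $O(d^{-1/4})$ near them.
\item[(b)] $\bar\Pi=\Pi\sigma_1$ on the bands, and $e^{\pi i/4}\,\Pi\,e^{i\Omega_j\sigma_3/\e}$ is real on gap $j$.
\item[(c)] At infinity, $\Pi=N_0+O(\lb^{-1})$ for NLS, and $\Pi=N(\sqrt\lb)(I+O(\lb^{-1/2}))$ for CH.
\end{itemize}
This problem has a classical solution; compare \cite{DIZ}. Let
\[
\gamma=\prod_{j=0}^g\frac{(\lb-E_{2j})^{1/2}}{(\lb-E_{2j-1})^{1/2}},\qquad \gamma_\pm=\frac{\gamma^{-1/2}\pm\gamma^{1/2}}2,\qquad \mathbf e=(\tfrac12,\dots,\tfrac12),
\]
omitting the factor with $E_{-1}$ for CH, and write $\A_\infty=\A(\infty)$. Then
\begin{align*}
&\Pi=\frac{N_0}{F(0)}\begin{pmatrix}\gamma_+F(\A-\A_\infty)&\gamma_-F(-\A-\A_\infty)\\ \gamma_-F(\A+\A_\infty)&\gamma_+F(-\A+\A_\infty)\end{pmatrix}&&\mbox{for NLS},\\
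&\Pi=\gamma^{-\sigma_3/2}\begin{pmatrix}F(\A)/F(0)&F(-\A)/F(0)\\ iF(\mathbf e+\A)/F(\mathbf e)&-iF(\mathbf e-\A)/F(\mathbf e)\end{pmatrix}&&\mbox{for CH}.
\end{align*}
To check (b), use that $\bar\A=-\A$ modulo $\mathbb Z^g$ on the bands, that $\bar\A=\A-\tau e_j$ on gap $j$, and that $F(w+\tau e_j)=e^{-2\pi iZ_j}F(w)$.

Condition (a) follows from the theorems of Abel and Riemann. The $g$ zeros of $\theta(\A)$ are the $E_{2j-1}$ with $j\geq1$, and those of $\theta(\mathbf e+\A)$ are the $E_{2j}$ with $j\geq1$. For NLS, those of $\theta(\A\pm\A_\infty)$ are the finite points where $\gamma=\pm1$.

Liouville's theorem gives $\det\Pi=-2i$. All bounds are uniform in $Z$ because $\theta>0$ on $\R^g$. For $g=0$ we have $\Pi=N(\gamma)$.

We add a WKB correction. Put $\beta=\frac14\partial_y\log(b/a)$, so that $\partial_yN^{-1}=\beta\sigma_1N^{-1}$, and define
\begin{gather*}
K_1=\frac{\e\beta}{2ip}\sigma_3\sigma_1,\qquad K_2=\frac\e{2ip}\sigma_3\,\partial_yK_1,\qquad K=K_1+K_2,\\
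\tilde T_{\rm out}=\Pi\,e^{iG\sigma_3/\e}(I+K)N^{-1}.
\end{gather*}
This matrix is real on the real line, by (b) and because $NKN^{-1}$ is real there. For fixed $y$ it is analytic in $\lb$, and a direct computation gives
\[
\partial_y\tilde T_{\rm out}+\e^{-1}\tilde T_{\rm out}U=\Pi\,e^{iG\sigma_3/\e}\big(\partial_yK_2+\beta K\sigma_1\big)N^{-1}.
\]
For $d\geq\e^{1/2}$, Lemma \ref{base} gives $K=O(\e d^{-3/2})$. Since $G$ is real at $y(\lb)$, the exponential is unitary, and we find
\begin{equation}\label{Wout}
|W|\leq C\e\,d^{-5/2}.
\end{equation}
This bound includes the contribution of $U^\e-U$. It also holds at infinity, where $\beta=O(\lb^{-1})$ and $K_j=O(\e\lb^{-1-j})$ for NLS, and $\nabla y=O(|\lb|^{-2})$ for CH.

\subsection{Local parametrix near $E_j$ using the Airy function}

For $\ell>0$ let
\[
\mathbf A_\ell(z)=\sqrt\pi\,\ell^{-\sigma_3/2}\begin{pmatrix}{\rm Ai}&{\rm Bi}\\{\rm Ai}'&{\rm Bi}'\end{pmatrix}(-z/\ell^2),\qquad C_1=I,\qquad C_2=I+\sigma_- .
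\]
With $\varsigma=\frac23z^{3/2}/\ell^3$, the classical expansions \cite{Olv} read
\begin{equation}\label{airy}
\mathbf A_\ell(z)N_0C_k=N(\sqrt z)\,(I+O(\varsigma^{-1}))\,e^{-i(\varsigma-\pi/4)\sigma_3}.
\end{equation}
They hold for $0\leq\arg z\leq\pi/2$ if $k=1$, and for $\delta\leq\arg z\leq\pi$ if $k=2$, for any fixed $\delta>0$. Complex conjugation gives the expansions of $\mathbf A_\ell\sigma_3N_0C_k$ in the mirror sectors.

We work in the disk $d\leq2\e^{1/2}$ around a turning point, with the notation (\ref{G0}) and $\ell=(\alpha\e)^{1/3}$. Let $U_0=\sigma_+-z_0\sigma_-$, and define
\begin{align*}
&T_0=\mathbf A_\ell(z_1)\mathbf A_\ell(z_0)^{-1},&&\Pi_0=N(\sqrt{z_1})&&\mbox{for type }(+),\\
&T_0=\mathbf A_\ell(z_1)\sigma_3\mathbf A_\ell(z_0)^{-1},&&\Pi_0=-iN(\sqrt{z_1})\sigma_1\sigma_3&&\mbox{for type }(-).
\end{align*}
If $\alpha=0$ we take instead $T_0=\exp[\e^{-1}(\kappa z-y+c)U_0]$. In each case $T_0$ is entire in $\lb$, real on the real line, and satisfies $\e\partial_yT_0=-T_0U_0$.

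By the remark after Lemma \ref{base}, we can use (\ref{airy}) with the same $k$ for $z_0$ and $z_1$. For $d\geq\ell^2$ this gives
\begin{equation}\label{T0}
T_0=\Pi_0\,(I+O(\ell^3d^{-3/2}))\,e^{iG_0\sigma_3/\e}N(\sqrt{z_0})^{-1},
\end{equation}
where we used that $\Im G_0=O(\e^{5/4})$ by (\ref{GG0}). For $d\leq\ell^2$ the Airy functions have bounded arguments. With $d_*=d+\ell^2$, we thus have $T_0^{\pm1}=d_*^{-\sigma_3/4}O(1)\,d_*^{\sigma_3/4}$ in the whole disk.

The matrix $\mathcal E=\Pi\,e^{i\Omega\sigma_3/\e}\Pi_0^{-1}$ is real on both sides of $E$ and is $O(d^{-1/2})$. So it is analytic in a fixed disk, and bounded there together with its inverse. We set $\tilde T_{\rm in}=\mathcal ET_0$. Then
\[
\mathcal L\tilde T_{\rm in}=\e^{-1}(\db y)\,\tilde T_{\rm in}(U^\e-U_0),\qquad U^\e-U_0=O(d)\sigma_++O(d^2+\e^2)\sigma_- .
\]
Conjugation by $\Pi_0$ costs a factor $(d_*/d)^{1/2}$, so
\[
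|W|\leq C\e^{-1}(d_*/d)^{1/2}\big(d\,d_*^{1/2}+(d^2+\e^2)d_*^{-1/2}\big)\leq Cd^{-1/2}.
\]
On the annulus $\e^{1/2}\leq d\leq2\e^{1/2}$, (\ref{GG0}) and (\ref{T0}) give $\Pi^{-1}\tilde T_{\rm in}\tilde T_{\rm out}^{-1}\Pi=I+O(\e^{1/4})$. We glue on this annulus. Together with (\ref{glue}) and (\ref{Wout}), we obtain
\begin{equation}\label{Wall}
|W|\leq C\,d^{-1/2}\min(1,\e/d^2).
\end{equation}

\subsection{Local parametrix near $0$ for the CH equation}

In the disk around $0$ we take $\tilde T_{\rm in}=\Pi\,e^{iS\sigma_3/\e}\mathcal W(y,0,\lb)^{-1}$. It is real on the real line, and $\mathcal L\tilde T_{\rm in}=0$. By (\ref{W0}) it matches $\tilde T_{\rm out}$ up to $O(\e)$ on a fixed annulus, where we glue. So (\ref{Wall}) remains valid. Inside the annulus,
\begin{equation}\label{R0}
R\,\Pi=\mathcal W(X,t,\lb)\,e^{-iS\sigma_3/\e},
\end{equation}
which is analytic and invertible at $0$ by (\ref{weylCH}).

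\subsection{Local parametrix near $v$ using the Painlev\'e II model problem}

We recall the following facts \cite{FIKN,CG}. For real $s$ there is an entire matrix function $\Psi(w)$ with determinant $1$. It solves a linear ODE with polynomial coefficients and satisfies $\overline{\Psi(\bar w)}=\sigma_1\Psi(w)\sigma_1$. Locally uniformly in $s$,
\begin{equation}\label{psi}
\Psi(w)C_k=\Big(I+\frac{\Psi_1}w+O(w^{-2})\Big)e^{-i(\frac43w^3+sw)\sigma_3},\qquad\Psi_1=\frac1{2i}\begin{pmatrix}\mathcal H&q\\-q&-\mathcal H\end{pmatrix},
\end{equation}
where $\mathcal H=\int_s^\infty q^2$. Here $k=1$ within an angle $\pi/6$ of the real line, and $k=2$ for $\pi/6\leq\arg w\leq5\pi/6$.

Both in (\ref{airy}) and in (\ref{psi}), we may use $k=2$ in the whole closed upper half plane if we insert a bounded triangular factor. That factor is exponentially close to $I$ away from the real line.

\subsubsection*{Local variables}
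By (\ref{edge}), $\phi=-\Phi$ has a cubic critical point at $v$ when $X=X^-$. By the smooth normal form theorem \cite[Theorem 7.5.13]{Hor}, on the real line
\[
\phi(\mu;X)=\phi_0(X)-\tfrac43w^3-s_0(X)w .
\]
Here $w(\mu,X)$, $\phi_0$, and $s_0$ are smooth, and $w=s_0=0$, $w_\mu=\frac12\Gamma^{1/3}$ at $(v,X^-)$. We put $s=\e^{-2/3}s_0(X)$. Since $\partial_X\phi=P$,
\begin{equation}\label{s0}
s=-\frac{2P_\lb(X-X^-)}{\Gamma^{1/3}\e^{2/3}}+O(\e^{2/3}),\qquad \phi_0=-\Phi(v)+P(X-X^-)+O(\e^{4/3}).
\end{equation}
Extend $w$ almost analytically. Since $|\zeta|\geq c_0\eta$, the flat errors can be absorbed into $\zeta$, so that (\ref{langer}) becomes the exact identity
\begin{equation}\label{exact}
G(y,\lb)=\phi_0-\tfrac43w^3-s_0w+\tfrac23\zeta^{3/2}.
\end{equation}

We work in a small disk $|\lb-v|\leq2\delta$. By (\ref{exact}), $y(\lb)\in[c_-,c_+]$ there, and $\partial_\lb G$ is bounded. Hence $|\nabla y|=|\partial_\lb G|/\Im p\leq C/\eta$. We replace the base point by $y(\lb+i\e\chi_1(\lb))$, where $\chi_1$ is a cutoff equal to $1$ for $|\lb-v|\leq\delta/2$ and to $0$ for $|\lb-v|\geq\delta$. For the new base point,
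\begin{equation}\label{newy}
|\nabla y|\leq\frac C{\eta+\e},\qquad \Im G=O(\e).
\end{equation}

\subsubsection*{Construction of the parametrix}
Let
\[
l=(-a/\zeta_y)^{1/2},\qquad \mathbf F=\begin{pmatrix}l&0\\ \e l_y/a&1/l\end{pmatrix}\mathbf A_{\e^{1/3}}(\zeta).
\]
Using $\zeta\zeta_y^2=ab$, one checks that $\e\partial_y\mathbf F=(U+O(\e^2)\sigma_-)\mathbf F$ and $l^{\sigma_3}N(\sqrt\zeta)=N$. We define
\[
\tilde T_{\rm in}=\Pi_1\,\Psi(\e^{-1/3}w)\,N_0^{-1}\mathbf F^{-1},\qquad \Pi_1=\Pi\,e^{i(\phi_0/\e+\pi/4)\sigma_3},\qquad \Delta=\frac{\e^{1/3}}w\,\Pi_1\Psi_1\Pi_1^{-1}.
\]
By the symmetries of $\Pi$ and $\Psi$, both $\tilde T_{\rm in}$ and $\Delta$ are real on the real line.

Insert (\ref{airy}) and (\ref{psi}) with $k=2$. By (\ref{exact}), the exponentials combine to $e^{iG\sigma_3/\e}$, which is bounded by (\ref{newy}). Thus $\tilde T_{\rm in}^{\pm1}=O(\e^{-1/6})$. The part of $(\mathcal L\tilde T_{\rm in})\tilde T_{\rm in}^{-1}$ proportional to $\db y$ is therefore $O(\e^{2/3}/(\eta+\e))$.

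The remaining part is the $\db$-derivative at fixed $y$. It comes only from the flat functions $\db w$, $\db\zeta$, $\db l$, $\db l_y$. For $\eta\leq\e^{1/4}$ it is smaller than any power of $\e$, by the ODEs for $\Psi$ and $\mathbf A_\ell$. For $\eta\geq\e^{1/4}$ the triangular factors are exponentially close to $I$, and
\[
\tilde T_{\rm in}=\big(I+\Delta+O(\e^{2/3}w^{-2})\big)\,\Pi\,e^{iG\sigma_3/\e}\big(I+O(\e\zeta^{-3/2})\big)N^{-1}.
\]
Here $\Pi$, $G$, and $N$ are analytic at fixed $y$, and the errors can be differentiated in $w$ and $\zeta$ by Cauchy's estimates. In both regions, therefore, this part equals $\db\Delta+O(\e^{2/3})$, where $\db\Delta$ is taken pointwise.

On the annulus $\delta\leq|\lb-v|\leq2\delta$, the variable $\zeta$ stays away from $0$, and it is positive on the real line. Using $k=1$ near the real line and $k=2$ elsewhere, we get $\tilde T_{\rm in}=(I+\Delta+O(\e^{2/3}))\tilde T_{\rm out}$. We glue on this annulus. In the disk around $v$, (\ref{Wall}) is then replaced by
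\begin{equation}\label{Wv}
\Pi W\Pi^{-1}=-\db(\chi\Delta)+O\Big(\frac{\e^{2/3}}{|\eta|+\e}\Big),\qquad\db(\chi\Delta)=O(\e^{1/3}).
\end{equation}

\section{Asymptotics for $R$ and for the NLS and CH solutions}\label{sec:R}

\begin{proposition}\label{propR}
For small $\e$, equation (\ref{dbR}) has a solution
\[
\hat R(\lb)=I+\frac1\pi\int_\C\frac{\mathcal F(\mu)}{\lb-\mu}\,d^2\mu,\qquad \mathcal F=\hat R\,\Pi W\Pi^{-1},
\]
with $\hat R\,\Pi=\Pi+O(\e^{1/4}d^{-1/4})$. For NLS, $R=\hat R$. For CH, the first rows of $R$ and $\hat R$ agree.
\end{proposition}
\begin{proof}
We have
\[
|\Pi(\mu)^{-1}\Pi(\lb)|\leq C\,\frac{(|\lb-\mu|+d(\mu))^{1/2}}{d(\lb)^{1/4}d(\mu)^{1/4}}.
\]
If both points are near the same $E_j$, this follows from $\Pi=\mathcal E\,\Pi_0e^{-i\Omega\sigma_3/\e}$. Otherwise it follows from conditions (a) and (c) for $\Pi$. We solve
\[
\hat Y(\lb)=\Pi(\lb)+\frac1\pi\int_\C\frac{\hat Y(\mu)W(\mu)\Pi(\mu)^{-1}\Pi(\lb)}{\lb-\mu}\,d^2\mu
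\]
among functions bounded by a multiple of $d^{-1/4}(1+d)^{1/2}$. The integral of $(|\lb-\mu|+r)^{1/2}/|\lb-\mu|$ over $\{r\leq d(\mu)\leq2r\}$ is $O(r^{3/2})$. By (\ref{Wall}), the integral operator therefore maps the unit ball to functions bounded by
\[
C\,d^{-1/4}\sum_{r\in2^{\mathbb Z}}r^{1/2}(1+r)^{1/2}\min(1,\e/r^2)\leq C\e^{1/4}d^{-1/4}.
\]
The disk around $v$ adds $O(\e^{1/3}d^{-1/4})$, by (\ref{Wv}). So the Neumann series converges, and we put $\hat R=\hat Y\Pi^{-1}$. Then $\hat R\to I$ at infinity. The matrix $\hat RR^{-1}$ is entire, since its singularities at the $E_j$ are $O(d^{-1/2})$.

To identify it, fix $\e$ and let $\lb\to\infty$. For CH we have $G=O(|\lb|^{-1/2})$, so (\ref{TinfCH}) gives
\[
R=N(\sqrt\lb)\,(I+O(\lb^{-1/2}))\,N(\sqrt\lb)^{-1}.
\]
Hence $\hat RR^{-1}$ is constant, with first row $(1,0)$.

For NLS, we write $T$ in terms of the Weyl solutions and use (\ref{weylNLS}). We have $y=O(|\lb|)$ and
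\[
p=\lb+\tfrac12\vartheta_0'-\frac{n_0}{2\lb}+O(\lb^{-2}),\qquad N=N_0\Big(I+\frac{\sqrt{n_0}}{2\lb}\sigma_1+O(\lb^{-2})\Big).
\]
The exponents combine to $iG\sigma_3/\e+O(\lb^{-1})$. Along rays in $\C^+$ we obtain
\begin{equation}\label{RNLS}
N_0^{-1}R\,\Pi=I+O(\lb^{-1}),\qquad (N_0^{-1}R\,\Pi)_{21}=\frac{\psi\,e^{-i\vartheta/\e}}{2\lb}+O(\lb^{-2}).
\end{equation}
By Gronwall's inequality, $\hat RR^{-1}$ has order at most $2$. It tends to $I$ on the six rays $\arg\lb\in\frac\pi6+\frac\pi3\mathbb Z$. By the Phragm\'en-Lindel\"of principle it equals $I$.
\end{proof}

Write $Y=R\,\Pi$. For CH, (\ref{weylCH}) and (\ref{R0}) give
\begin{equation}\label{recCH}
x=\bar x+\e\log\frac{Y_{12}(0)}{Y_{11}(0)},\qquad u=2\,\partial_\lb\log(Y_{11}Y_{12})(0)+O(\e),
\end{equation}
where we used that $\det\mathcal W=-2i+O(\e)$ near $0$, by (\ref{W0}).

\begin{proof}[Proof of Theorem \ref{thm2}]
For $d\leq1$ we have $|\mathcal F|\leq Cd^{-1/2}|W|$, which has integral $O(\e^{1/2})$ by (\ref{Wall}). For $d\geq1$, $\mathcal F$ is $O(\e d^{-5/2})$ for NLS and $O(\e d^{-2})$ for CH.

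For NLS it follows that $\hat R=I+R_1/\lb+o(\lb^{-1})$ with $R_1=O(\e^{1/2})$. Since $4\lb\gamma_-\to\sum_j(E_{2j}-E_{2j-1})$, equation (\ref{RNLS}) gives (\ref{bulkNLS}).

For CH, $\hat R$ is analytic and equal to $I+O(\e^{1/2})$ in a fixed disk around $0$. There $\Pi_{11}$ and $\Pi_{12}$ are bounded away from zero, because $\A(0)$ is real. So (\ref{recCH}) gives (\ref{bulkx}) and (\ref{bulku}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $X-X^-=O(\e^{2/3})$. Outside the disk around $v$, the contribution of $\mathcal F$ is $O(\e^{1/2})$ as before. Inside it, $\hat R=I+O(\e^{1/4})$. So by (\ref{Wv}), $\mathcal F$ equals $-\db(\chi\Delta)$ up to an error $O(\e^{7/12})$ in $L^1$.

The function $\Delta$ has a simple pole at the zero $v'=v+O(\e^{2/3})$ of $w$. Let $\Delta_v$ be its residue. Then $\chi\Delta-\Delta_v/(\lb-v')$ is smooth and vanishes at infinity, so it is the Cauchy transform of its $\db$-derivative. Hence, away from the disk and the $E_j$,
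\[
\hat R=I+\frac{\Delta_v}{\lb-v}+O\Big(\frac{\e^{1/2}}{|\lb-v|}\Big),
\]
for large $\lb$ in the NLS case and for $\lb$ near $0$ in the CH case. We compute $\Delta_v$ from $\Pi=N(\gamma)$, (\ref{psi}), and (\ref{s0}). Take $\gamma=\gamma(v)$, and define $s$ and $\Theta$ with $\xi=X-X^-$. Then
\[
\Delta_v=\frac{\e^{1/3}}{\Gamma^{1/3}}\begin{pmatrix}q\cos\frac\Theta\e&\gamma^{-1}\big(q\sin\frac\Theta\e-\mathcal H\big)\\[1mm] \gamma\big(q\sin\frac\Theta\e+\mathcal H\big)&-q\cos\frac\Theta\e\end{pmatrix}+O(\e^{2/3}).
\]

For NLS, (\ref{RNLS}) gives $\psi e^{-i\vartheta/\e}=\sqrt n+2(N_0^{-1}\Delta_vN_0)_{21}+O(\e^{1/2})$. Since $\gamma+\gamma^{-1}=2P_\lb$ and $\gamma-\gamma^{-1}=-2\sqrt n/P$, this is (\ref{edgeNLS}).

For CH we find, near $\lb=0$,
\[
\frac{Y_{12}}{Y_{11}}=1+O(\e^{1/3}),\qquad Y_{11}Y_{12}=\frac1{(\lb-r_+)^{1/2}}\Big(1+\frac{2(\Delta_v)_{11}}{\lb-v}+O(\e^{1/2})\Big).
\]
Since $r_+=E+O(\e^{2/3})$, (\ref{recCH}) gives (\ref{edgeCH}) with $\xi=X-X^-$. It also gives
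\[
x-x^-=2\sqrt E\,(X-X^-)+O(\e^{4/3}).
\]
As $x$ is continuous in $X$, every $x$ with $x-x^-=O(\e^{2/3})$ is obtained in this way. Replacing $X-X^-$ by $(x-x^-)/(2\sqrt E)$ changes (\ref{edgeCH}) by $O(\e^{2/3})$, which completes the proof.
\end{proof}

\end{document}
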